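\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\x}{\mathbf x}
\newcommand{\h}{\mathbf h}
\newcommand{\LL}{\mathcal L}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{A prime and two squares from a thin set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a base $g\geq 10^{100}$ and a digit. We prove that every large integer can be written as $p+x^2+y^2$, where $p$ is prime and neither $x$ nor $y$ uses that digit, and that $x^2+y^2+1$ is prime for infinitely many such $x$ and $y$. More generally, we find the order of magnitude of the number of prime values of size $X$ of a shifted binary quadratic form, on sets of lattice points of density as small as $X^{-1/40+\varepsilon}$, under hypotheses on the Fourier transform of the set. In particular there are infinitely many primes $x^2+y^2+1$ with $0\leq y\leq x^{19/20+\varepsilon}$. The proof combines Linnik's dispersion method with Kloosterman's refinement of the circle method.
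\end{abstract}

\maketitle

\section{Introduction}

Few binary additive problems with a prime variable have been solved. The best known example was posed by Hardy and Littlewood \cite{HL}, treated under the generalized Riemann hypothesis by Hooley \cite{Ho}, and settled by Linnik \cite{Li}: every large integer $n$ has a representation
\begin{equation}\label{HL}
n=p+x^2+y^2 .
\end{equation}
The same methods show that, for every $a\neq 0$, the equation
\begin{equation}\label{shift}
p=x^2+y^2+a
\end{equation}
has infinitely many solutions. Iwaniec \cite{Iw} extended this to general quadratic polynomials in two variables.

Both equations should remain soluble when $(x,y)$ is confined to a \emph{thin} set, that is, a set with $O(X^{1-\delta})$ points in the disc of radius $X^{1/2}$. The extreme case $y=0$ contains Landau's problem on primes $x^2+1$. Primes have been found in thin sets of values of norm forms, for instance by Friedlander and Iwaniec \cite{FI} and by Heath-Brown \cite{HB1}. Pratt \cite{Pr} treated $p=x^2+y^2$ where the decimal expansion of $y$ omits given digits. These proofs depend on factorization in a number field, which is lost when the shift $a$ is introduced.

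For \eqref{HL} and \eqref{shift} much less is known. Bredikhin and Linnik \cite{BL} and Heath-Brown \cite{HB2} studied the distribution of the solutions of \eqref{HL}; the latter paper allows fixed congruence classes, and sectors whose angle is a small negative power of $\log n$. Blomer, Grimmelt, Li and Rydin Myerson \cite{BGLR} take $x$ and $y$ to be almost primes. The method with which Green and Peluse \cite{GP} recently treated four squares of primes accepts very general weights, but it gains only a factor $n^{o(1)}$. Assing, Blomer and Li \cite[Theorem 1.3]{ABL}, extending work of Pitt \cite{Pi}, obtain a power saving for Hecke eigenvalues at shifted primes, with polynomial dependence on the conductor. Applied to theta series, this should give \eqref{HL} in sectors of angle $n^{-c}$ for some small unspecified $c>0$. Such an argument is limited to sets that can be described by Hecke characters of small conductor. To our knowledge, neither equation has been solved in a thin set of another kind, such as the pairs of integers with a missing digit. (In the work of Nath \cite{Na} the missing digit is imposed on $p$.)

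We solve this problem for sets whose Fourier transform is small on average. Let $Q$ be an integral binary quadratic form of discriminant $\Delta\neq 0$, and let $G\geq 1$ be divisible by every prime factor of $2\Delta$. Put $F=Q+a$. For $X\geq 3$ and a finitely supported function $f:\mathbb Z^2\to[0,1]$, write
$$
V=\sum_{\x}f(\x),\qquad
\hat f(\boldsymbol\xi,t)=\sum_{\x}f(\x)\,e\Bigl(\boldsymbol\xi\cdot\x+\frac{tF(\x)}{X}\Bigr),\qquad
Z=\exp\bigl((\log X)^{2/5}\bigr),
$$
where $e(u)=\exp(2\pi iu)$.

\begin{definition}
Let $C\geq1$ and $\delta>0$. We call $f$ \emph{admissible} if $V\geq X^{1-\delta}$, if every $\x$ in its support satisfies $|\x|\leq CX^{1/2}$, $Q(\x)\neq0$ and $X\leq F(\x)\leq 2X$, and if the next two conditions hold.

First, for every integer $k\geq1$ and every real $t$, with $T=1+|t|$,
\begin{equation}\label{A1}
\Phi(k,t):=\sum_{\h\in(\mathbb Z/k\mathbb Z)^2}\bigl|\hat f(\h/k,t)\bigr|
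\leq CV\Bigl\{\frac{(kT)^{1/16}}{T}+X^{\delta-1}k\,(X^{1/2}+kT)\Bigr\}.
\end{equation}

Second, if $|t|\leq Z$, and if the order of $\boldsymbol\xi\in(\mathbb Q/\mathbb Z)^2$ is at most $Z$ and has a prime factor not dividing $G$, then
\begin{equation}\label{A2}
|\hat f(\boldsymbol\xi,t)|\leq CV/Z .
\end{equation}
\end{definition}

Let $\chi=\bigl(\frac{\Delta}{\cdot}\bigr)$, and set
$$
\mathfrak S=\prod_{p\nmid Ga}\Bigl(1+\frac{\chi(p)}{p(p-1)}\Bigr)\prod_{p\mid a,\ p\nmid G}\Bigl(1-\frac{\chi(p)}{p}\Bigr),\qquad
V^*=\frac{G}{\varphi(G)}\sum_{(F(\x),G)=1}f(\x).
$$
The expected number of prime values of $F$, weighted by $f$, is $\mathfrak SV^*/\log X$.

\begin{theorem}\label{main}
Fix $Q$, $G$, $C$ and $0<\delta<1/40$. There is $X_0$ such that, for $X\geq X_0$, for every integer $a$ with $1\leq|a|\leq CX$ and for every admissible $f$,
$$
\frac1{50}\,\frac{\mathfrak SV^*}{\log X}-\frac{V}{(\log X)^2}
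\leq\sum_{F(\x)\ \mathrm{prime}}f(\x)\leq
4\,\frac{\mathfrak SV^*}{\log X}+\frac{V}{(\log X)^2}.
$$
\end{theorem}

Since $\mathfrak S\gg1/\log\log X$, this gives the order of magnitude whenever $V^*\gg V$. We do not obtain an asymptotic formula. We use Siegel's theorem, so our proof does not give a value of $X_0$.

The main step is a bound for bilinear sums with one variable in $[X^{1/40},X^{4/25}]$. As in \cite{Li} and \cite{Pi}, the Cauchy--Schwarz inequality leads to a dispersion, here attached to the quadrics $n_2F(\x_1)=n_1F(\x_2)$. We apply Kloosterman's idea \cite{Kl} of summing over the numerators in the circle method. The resulting bound is insensitive to additive twists in $\x_1$ and $\x_2$, and this is why general weights $f$ are allowed. Because the dispersion is the integral of a square, we may use overlapping arcs in place of a Farey dissection. No spectral theory is needed. The primes are then detected by a sieve in the manner of Duke--Friedlander--Iwaniec \cite{DFI}, Harman \cite{Ha} and Ford--Maynard \cite{FM}.

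Our first application, proved in \S\ref{secdigits}, concerns missing digits. Put $\mathfrak s(n)=\prod_{p\mid n}(1-\chi_4(p)/p)$, where $\chi_4$ is the non-principal character modulo $4$.

\begin{corollary}\label{digits}
Let $g\geq10^{100}$ and $\vartheta=\log(g-1)/\log g$. Let $\mathcal D$ be the set of positive integers whose expansion in base $g$ omits a given digit.
\begin{enumerate}
\item For every large $n$, equation \eqref{HL} has $\gg_g\mathfrak s(n)\,n^{\vartheta}/\log n$ solutions with $x,y\in\mathcal D$.
\item For every $a\neq0$ and every large $X$, equation \eqref{shift} has $\gg_{g,a}X^{\vartheta}/\log X$ solutions with $p\leq X$ and $x,y\in\mathcal D$.
\end{enumerate}
\end{corollary}

The second application, proved in \S\ref{secstrip}, concerns narrow strips.

\begin{corollary}\label{strip}
Let $19/40<\theta<1/2$, and let $\mathcal R\subset\mathbb R^2$ be a ray from the origin.
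\begin{enumerate}
\item For $n\geq n_0(\theta)$, equation \eqref{HL} has $\gg_\theta\mathfrak s(n)\,n^{1/2+\theta}/\log n$ solutions with $(x,y)$ within distance $n^\theta$ of $\mathcal R$.
\item Suppose that $a\neq0$, that $Q+a$ has no fixed prime divisor, and that $Q$ is positive on $\mathcal R\setminus\{0\}$. For large $X$ there are $\gg X^{1/2+\theta}/\log X$ lattice points within distance $X^\theta$ of $\mathcal R$ at which $Q+a$ is a prime in $[X,2X]$. The constant depends on $Q$, $a$, $\mathcal R$ and $\theta$.
\end{enumerate}
\end{corollary}

Thus \eqref{HL} is soluble with $|y|\leq n^{19/40+\varepsilon}$. There are also infinitely many primes $x^2+y^2+1$ with $0\leq y\leq x^{19/20+\varepsilon}$, and infinitely many primes $xy+1$ with $|x-y|\leq x^{19/20+\varepsilon}$.

\section{Conventions and lemmas}

\subsection{Conventions}
We take $X$ large and put
$$
\LL=\log X,\qquad L=\exp(\LL^{1/3}),\qquad z=(2X)^{4/25}.
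$$
Every fixed power of $L$ is $Z^{o(1)}$. The letter $\varepsilon$ denotes an arbitrarily small positive number, not always the same. Implied constants may depend on $Q$, $G$, $C$, $\delta$ and $\varepsilon$, but not on $a$ or $f$. A star restricts a sum to reduced residue classes, $c_k$ is the Ramanujan sum, and $\tau$, $\tau_3$ are the usual divisor functions. We write $n\sim N$ for $N<n\leq2N$. A positive integer is \emph{rough} if it has no prime factor $\leq z$.

For a summable sequence $(A(n))_{n\in\mathbb Z}$ we put $\hat A(\alpha)=\sum_nA(n)e(n\alpha)$. We fix a smooth $w:\mathbb R\to[0,1]$, supported on $[1/2,3]$ and equal to $1$ on $[1,2]$. For $\ell\neq0$, and for $(c,k)=1$, we define
$$
\kappa_\ell(k)=\prod_{p^\nu\|k,\ p\nmid G\ell}2p^{-\nu/2},\qquad
\gamma(c,k;\h)=\frac1{k^2}\sum_{\x\bmod k}e\Bigl(\frac{cF(\x)-\h\cdot\x}{k}\Bigr).
$$

\subsection{Lemmas}
We use the Weil--Sali\'e bound for Kloosterman sums \cite[Chapters 11 and 12]{IK}: if $p\nmid2m$ and $\nu\geq1$, then for every integer $u$,
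\begin{equation}\label{weil}
\Bigl|\ \sums_{c\bmod p^\nu}e\Bigl(\frac{mc+u\bar c}{p^\nu}\Bigr)\Bigr|\leq2p^{\nu/2}.
\end{equation}
The first lemma collects standard facts on Gauss sums.

\begin{lemma}\label{gauss}
With $k_p=k/p^\nu$ we have
$$
\gamma(c,k;\h)=\prod_{p^\nu\|k}\gamma(c\overline{k_p},p^\nu;\overline{k_p}\h),\qquad
|\gamma(c,k;\h)|\leq|\Delta|^{1/2}k^{-1}.
$$
If $(k,G)=1$, then
\begin{equation}\label{eval}
\gamma(c,k;\h)=\frac{\chi(k)}{k}\,e\Bigl(\frac{ac+\overline{\Delta c}\,Q(h_2,-h_1)}{k}\Bigr).
\end{equation}
For every $k$ we have $\sum^*_{c\bmod k}\gamma(c,k;\h)\ll\kappa_a(k)$.
\end{lemma}

\begin{proof}
The product formula is the Chinese remainder theorem. Let $H$ be the Hessian matrix of $Q$, so that $\det H=-\Delta$. Squaring and differencing gives
$$
k^2|\gamma(c,k;\h)|^2\leq\#\{\x\bmod k:\ H\x\equiv0\}\leq|\Delta|.
$$
For \eqref{eval}, complete the square, diagonalize $Q$ modulo $k$, and evaluate the two quadratic Gauss sums. The last sum factors over the primes dividing $k$. We bound the factors with $p\mid Ga$ trivially, and the others by \eqref{eval} and \eqref{weil}.
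\end{proof}

The next lemma is the source of cancellation in the dispersion.

\begin{lemma}\label{corr}
Let $n_1\neq n_2$ be positive and squarefree, and put $\ell=an_1n_2(n_1-n_2)$. For $i=1,2$ let $n_i=d_id_i'$ with $(d_i',q)=1$, let $\h_i\in\mathbb Z^2$, and define
\begin{equation}\label{defK}
K_i(b)=\sums_{\substack{c\bmod d_iq\\ d_i'c\equiv b\bmod q}}\gamma(c,d_iq;\h_i).
\end{equation}
Then
$$
\sums_{b\bmod q}K_1(b)\overline{K_2(b)}\ll\frac{\kappa_\ell(q)}{q}\,\kappa_a(d_1)\,\kappa_a(d_2).
$$
\end{lemma}

\begin{proof}
By Lemma \ref{gauss}, $K_i(b)=\prod_pK_{i,p}(b)$, where $K_{i,p}(b)$ depends only on $b$ modulo $p^\mu$, with $p^\mu\|q$ and $\mu\geq0$. Hence the sum over $b$ also factors.

Suppose that $p\mid q$ and $p\nmid G\ell$. Then $K_{i,p}(b)$ has a single term, equal to
$$
\chi(p^\mu)\,p^{-\mu}\,e\bigl((a\,\overline{n_iq_p}\,b+u_i\bar b)/p^\mu\bigr),
$$
where $q_p=q/p^\mu$ and $u_i$ is independent of $b$. Since $p\nmid a(\overline{n_1}-\overline{n_2})$, the local sum over $b$ is at most $2p^{-3\mu/2}$ in modulus, by \eqref{weil}.

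For $p\mid G\ell$ we use the Cauchy--Schwarz inequality. Let $p^\nu\|d_iq$, so that $\nu\in\{\mu,\mu+1\}$. The sum $K_{i,p}(b)$ has at most $p^{\nu-\mu}$ terms. Therefore $\sum_b^*|K_{i,p}(b)|^2\leq p^{-\mu}$, with an extra factor $|\Delta|$ if $p\mid G$. It remains to show that
\begin{equation}\label{local}
\sums_{b\bmod p^\mu}|K_{i,p}(b)|^2\leq4p^{-\mu-1}\qquad(p\mid d_i,\ p\nmid Ga).
\end{equation}
Here the terms of $K_{i,p}(b)$ are $\chi(p^\nu)p^{-\nu}e((a'c+u'\bar c)/p^\nu)$, with $\nu=\mu+1$ and $p\nmid a'$. If $\mu=0$, then \eqref{local} is \eqref{weil}. If $\mu\geq1$, write $c=c_0+jp^\mu$, so that $\bar c\equiv\overline{c_0}-jp^\mu\overline{c_0}^{\,2}\pmod{p^\nu}$. The sum over $j$ vanishes unless $a'c_0^2\equiv u'\pmod p$. This leaves at most $2p^{\mu-1}$ values of $b$, for each of which $|K_{i,p}(b)|\leq p^{-\mu}$.
\end{proof}

We need some averages of $\kappa_\ell$. Put $\mathfrak d_s(n)=\sum_{d\mid n}\kappa_a(d)d^s$.

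\begin{lemma}\label{kappa}
For $1\leq|\ell|\leq X^3$ and $1\leq N\leq X$ we have
\begin{align*}
\sum_{k\geq1}\kappa_\ell(k)k^{-3/4}&\ll L^\varepsilon,&
\sum_{k\leq N}\kappa_\ell(k)&\ll N^{1/2}X^\varepsilon,\\
\sum_{n\leq N}\mu^2(n)\mathfrak d_{1/8}(n)^2&\ll NL^\varepsilon,&
\sum_{n\leq N}\mu^2(n)\mathfrak d_1(n)^2&\ll N^2X^\varepsilon.
\end{align*}
\end{lemma}

\begin{proof}
The integer $\ell$ has $O(\LL)$ prime factors, so $\sum_{p\mid\ell}p^{-3/4}\ll\LL^{1/4}$. The first bound follows from the Euler product. By Rankin's trick the second sum is $\ll N^{1/2+\varepsilon}\prod_{p\mid G\ell}(1-p^{-1/2})^{-1}$.

For squarefree $d$ we have $\kappa_a(d)\ll\tau(d)d^{-1/2}(d,a)^{1/2}$. Hence, for squarefree $n$,
$$
\mathfrak d_{1/8}(n)\ll\tau(n)^2(n,a)^{1/8},\qquad \mathfrak d_1(n)\ll\tau(n)^2n^{1/2}(n,a)^{1/2}.
$$
The third sum is thus $\ll N\LL^{15}\prod_{p\mid a}(1+16p^{-3/4})$, and the fourth is $\ll N^{2+\varepsilon}\tau(|a|)$.
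\end{proof}

\begin{lemma}\label{phase}
Let $v$ be smooth and compactly supported. For real $t$ and $\lambda$, with $T=1+|t|$,
$$
\int v(s)\,e(ts^2-\lambda s)\,ds\ll_vT^{-1/2}(1+|\lambda|/T)^{-3}.
$$
If $0$ is not in the support of $v$ and $\lambda=0$, the integral is $O_v(T^{-1})$.
\end{lemma}

\begin{proof}
When $|\lambda|\ll_vT$, the first bound is the second derivative test. The remaining assertions follow by repeated integration by parts.
\end{proof}

Finally we construct the sieve. Let $\rho^+$ be the indicator function of the rough integers, and let $\rho^-(n)=\rho^+(n)\sum_{d\mid n}\lambda_d$. Here $\lambda_1=1$ and, for distinct primes $p,p',p''>z$,
\begin{gather*}
\lambda_p=-1\ \text{ if }p\leq(2X)^{1/2},\qquad \lambda_{pp'}=1\ \text{ if }pp'<X^{1/2},\\
\lambda_{pp'p''}=-\max\Bigl(0,\ 15-24\,\frac{\log pp'p''}{\log2X}\Bigr).
\end{gather*}
All other $\lambda_d$ are $0$. Thus $\lambda_d$ is bounded and is supported on rough $d\leq(2X)^{5/8}$. Also $\rho^\pm(n)\ll1$ for $n\leq3X$. Weights of this general shape are studied in \cite{FM}.

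\begin{lemma}\label{sieve}
Let $I\subset[X/2,3X]$ be an interval.
\begin{enumerate}
\item If $n\in[X,2X]$ is prime, then $\rho^\pm(n)=1$. If $n\in[X,2X]$ is squarefree and composite, then $\rho^-(n)\leq0$.
\item If $|I|\geq X/Z$, then
$$
\sum_{n\in I}\rho^-(n)\geq\frac{|I|}{40\LL},\qquad\sum_{n\in I}\rho^+(n)\leq\frac{3.6\,|I|}{\LL}.
$$
\item We have $\sum_{n\in I}\rho^\pm(n)\psi(n)\ll X/Z$ for all non-principal characters $\psi$ of modulus at most $Z$, except possibly those induced by one real primitive character $\psi_1$. This character depends only on $X$, and its conductor exceeds $\LL^{20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $O(X/z)$ rough integers $n\leq3X$ fail to be squarefree, and we may ignore them. Let $n=p_1\cdots p_k$ be rough and squarefree, and put $u_i=\log p_i/\log2X>4/25$. Then $k\leq6$. Write
$$
\rho^-(n)=1-N_1+N_2-N_3,
$$
where $N_j\geq0$ comes from the divisors with $j$ prime factors.

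(i) The case $k=1$ is clear. In general $\sum u_i\leq1$ and $N_1\geq k-1$. Two pairs counted by $N_2$ cannot together contain all the $p_i$, because $n\geq X$. So $N_2$ is at most $0$, $1$, $3$ for $k=2$, $3$, $4$ respectively. This settles $k\leq4$, unless $k=4$ and $N_1=3$. In that case the three smallest primes have product below $(2X)^{1/2}$, and $N_3\geq3$. For $k=5,6$ we have $N_1=k$, so $1-N_1+N_2$ is at most $6$ and $10$ respectively. On the other hand
$$
N_3\geq15\binom k3-24\binom{k-1}2,
$$
and the right side equals $6$ and $60$ respectively.

(ii) Apply the prime number theorem, with the classical error term, to the largest prime factor. It shows that the counting measure of the vectors $(u_i)$ with $n\in I$, multiplied by $\LL/|I|$, tends uniformly in $I$ to
$$
\frac{du_1\cdots du_{k-1}}{u_1\cdots u_k}\quad\text{on}\quad\Bigl\{\tfrac4{25}\leq u_1\leq\dots\leq u_k,\ \sum u_i=1\Bigr\}.
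$$
The total mass, summed over $k$, is $\frac{25}4\omega(\frac{25}4)$, where $\omega$ is Buchstab's function \cite[\S7.2]{MV}. We have $\omega(u)\leq0.57$ for $u\geq2$. Indeed $u\omega(u)=1+\log(u-1)$ on $[2,3]$, and the bound propagates by $(u\omega(u))'=\omega(u-1)$. This proves the assertion for $\rho^+$.

Outside a null set, $1-N_1+N_2$ equals $1$ for $k=1$ and $0$ for $k=2$. For $k=3$ it equals $-2$ if $u_3<1/2$, and $0$ otherwise. For $k\geq4$ it is non-negative: any two pairs with $u_i+u_j>1/2$ intersect, so there are at most $k-1$ such pairs, and $N_2\geq\binom k2-(k-1)\geq k-1$. The limiting mass of $\rho^-$ is therefore at least $1-2J-J'$, where $J$ is the mass of $\{k=3,\ u_3<1/2\}$ and $J'$ is the integral of $N_3$. Integrating over $u_2$ gives
$$
J=\int_{4/25}^{1/4}\frac{-\log(1-2u)}{u(1-u)}\,du+\int_{1/4}^{1/3}\frac{\log(1/u-2)}{u(1-u)}\,du .
$$
The first integrand has positive Taylor coefficients, so it is convex. Its values at the endpoints are below $2.87$ and $3.70$, so the first integral is below $0.296$. The second integral equals $\int_1^2\log v\,dv/(1+v)$. By Chebyshev's integral inequality it is at most $(2\log2-1)\log\frac32<0.157$. Next, with $s=u_1+u_2+u_3$, and with the cofactor counted by Buchstab's function,
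\begin{align*}
J'&=\frac16\iiint_{u_i\geq4/25,\ s\leq5/8}\frac{15-24s}{u_1u_2u_3}\cdot\frac{25}4\,\omega\Bigl(\frac{25}4(1-s)\Bigr)\,du_1du_2du_3\\
&\leq\frac{0.57}6\Bigl(\frac{25}4\Bigr)^4\Bigl(\frac58-\frac{12}{25}\Bigr)^4<0.065 .
\end{align*}
Hence $1-2J-J'>0.029>1/40$.

(iii) We use the theorems of Landau--Page and Siegel \cite[Chapters 14, 20, 21]{Da}. With the stated exceptions, they give $\sum_{p\leq y}\psi(p)\ll y\exp(-c\LL^{1/2})$ for $z\leq y\leq3X$ and some $c>0$. Write $n=mp$, where $p$ is the largest prime factor. For fixed $m$, the prime $p$ runs over an interval on which the weight $\rho^\pm(mp)$ has bounded variation. Partial summation, followed by summation over $m$, gives $O(X\LL\exp(-c\LL^{1/2}))$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Put $A(n)=\sum_{F(\x)=n}f(\x)$. A non-zero integer has $O(X^\varepsilon)$ representations by $Q$ with $|\x|\leq CX^{1/2}$, so $A(n)\ll X^\varepsilon$. The rough integers that are not squarefree therefore have total weight $\ll X^{1+\varepsilon}/z\ll V/L$. By Lemma \ref{sieve}(i),
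\begin{equation}\label{sandwich}
\sum_n\rho^-(n)A(n)-O(V/L)\leq\sum_pA(p)\leq\sum_n\rho^+(n)A(n).
\end{equation}
From now on $\rho$ denotes either $\rho^+$ or $\rho^-$. For $\rho^+$ we take $\lambda_1=1$ and $\lambda_d=0$ for $d>1$.

\subsection{Removal of the major arcs}
Let $W$ be the product, over the primes $p\mid G$, of the largest power of $p$ not exceeding $L$. Let $\mathcal K$ be the set of integers $k_0r$ with $k_0\mid W$, $r\leq L$ and $(r,G)=1$. It contains every $k\leq L$, and its elements are at most $WL\leq L^{O(1)}$. With $\phi(t)=\max(0,1-|t|/L)$, define
$$
\Psi(\alpha)=\sum_{k\in\mathcal K}\ \sums_{c\bmod k}\phi\bigl(X\|\alpha-c/k\|\bigr),\qquad
B(n)=\int_0^1\Psi(\alpha)\hat A(\alpha)e(-n\alpha)\,d\alpha,
$$
and $E(n)=A(n)-B(n)$. Let
$$
\mathcal F(u)=\int\phi(X\beta)e(u\beta)\,d\beta=\frac LX\Bigl(\frac{\sin(\pi Lu/X)}{\pi Lu/X}\Bigr)^2
$$
be the Fej\'er kernel. Then $B(n)=\sum_mA(m)\mathcal F(n-m)\sum_{k\in\mathcal K}c_k(n-m)$, whence
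\begin{equation}\label{sizeB}
B(n)\ll L^{O(1)}VX^{-1}(1+|n|/X)^{-2}.
\end{equation}
In particular $E$ is summable, and $\hat E=(1-\Psi)\hat A$.

Suppose that $(c,k)=1$ and
\begin{equation}\label{range}
k(|t|+L)\leq X^{9/10}.
\end{equation}
Then no fraction other than $c/k$ with denominator in $\mathcal K$ lies within $L/X$ of $c/k+t/X$. Put $\Omega(k,t)=1-\phi(t)$ if $k\in\mathcal K$, and $\Omega(k,t)=1$ otherwise. Expanding $e(cF(\x)/k)$ in additive characters modulo $k$, we obtain
\begin{equation}\label{Ehat}
\hat E\Bigl(\frac ck+\frac tX\Bigr)=\Omega(k,t)\sum_{\h\bmod k}\gamma(c,k;\h)\,\hat f(\h/k,t).
\end{equation}
In both cases $0\leq\Omega(k,t)\leq(kT/L)^{1/16}$, with $T=1+|t|$. So \eqref{A1} gives
\begin{equation}\label{OmPhi}
\Omega(k,t)\Phi(k,t)\ll V\bigl\{L^{-1/16}k^{1/8}T^{-7/8}+X^{\delta-1}k\,(X^{1/2}+kT)\bigr\}.
\end{equation}

Let $\Pi$ be the product of the primes $p\leq z$. Since $\lambda_d$ is supported on rough integers, $\rho(n)=\sum_{n=dsm,\ s\mid\Pi}\lambda_d\,\mu(s)$. Therefore
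\begin{equation}\label{split}
\sum_n\rho(n)A(n)=\mathcal S_0+\mathcal S_1+\mathcal S_2,\qquad\mathcal S_0=\sum_nw(n/X)\rho(n)B(n),
\end{equation}
where $\mathcal S_1$ and $\mathcal S_2$ are the parts of
$$
\sum_d\sum_{s\mid\Pi}\sum_m\lambda_d\,\mu(s)\,w(dsm/X)\,E(dsm)
$$
with $s\leq X^{1/40}$ and $s>X^{1/40}$ respectively.

\subsection{Study of $\mathcal S_0$}
In this subsection $r$ runs over the integers $r\leq L$ coprime to $G$. The fractions with denominator in $\mathcal K$ are, uniquely modulo $1$, the numbers $j/W+b/r$ with $j$ modulo $W$ and $b$ reduced modulo $r$.

Let $|t|\leq L$. In $\hat A(j/W+b/r+t/X)$ we expand $e(bF(\x)/r)$ in the characters $e(\h\cdot\x/r)$. If $\h\not\equiv0\pmod r$, we also expand $e(jF(\x)/W)$ modulo $W$; all the resulting frequencies are covered by \eqref{A2}. The term $\h=0$ is given by \eqref{eval}. Thus
$$
\hat A\Bigl(\frac jW+\frac br+\frac tX\Bigr)=\frac{\chi(r)}re\Bigl(\frac{ab}r\Bigr)\hat A\Bigl(\frac jW+\frac tX\Bigr)+O\Bigl(\frac{L^{O(1)}V}Z\Bigr).
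$$
Inserting this in the definition of $B(n)$ gives
\begin{equation}\label{S0M}
\mathcal S_0=\sum_mA(m)\mathcal M(m)+O(VZ^{-1/2}),
\end{equation}
where, with $\mathcal F_m(u)=w(u/X)\mathcal F(u-m)$,
$$
\mathcal M(m)=\sum_r\frac{\chi(r)}r\,W\sum_{n\equiv m\bmod W}c_r(n-a)\rho(n)\mathcal F_m(n).
$$
Uniformly for $X\leq m\leq2X$ we have $0\leq\mathcal F_m\leq L/X$, $\mathcal F_m'\ll L^2/X^2$ and $\int\mathcal F_m=1+o(1)$.

The function $\rho$ is supported on integers coprime to $Wr$. So $\mathcal M(m)=0$ unless $(m,G)=1$, which we now assume. Expand $W\mathbf 1_{n\equiv m\bmod W}\,c_r(n-a)$ in Dirichlet characters modulo $Wr$. Since $\sum_{n\bmod r}|c_r(n)|\leq\tau(r)\varphi(r)$, all coefficients are $O(\tau(r))$. The coefficient of the principal character is
$$
\frac G{\varphi(G)}\cdot\frac{\mu(r)c_r(a)}{\varphi(r)}.
$$

By Lemma \ref{sieve}(iii) and partial summation, the non-principal characters not induced by $\psi_1$ contribute $O(L^{O(1)}/Z)$ to $\mathcal M(m)$. The conductor of $\psi_1$ is squarefree apart from a factor $4$ or $8$. Its largest divisor $r_1$ coprime to $G$ thus satisfies $r_1\gg\LL^{20}$. By trivial estimation, the characters induced by $\psi_1$ contribute
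$$
\ll\sum_{r\leq L,\ r_1\mid r}\tau(r)/r\ll\LL^{-3}.
$$
For the principal characters, note that $|\mu(r)c_r(a)|/\varphi(r)\leq\kappa_a(r)$. Lemma \ref{kappa} lets us complete the series:
$$
\sum_r\frac{\chi(r)\mu(r)c_r(a)}{r\varphi(r)}=\mathfrak S+O(L^{-1/5}).
$$
We have shown that
$$
\mathcal M(m)=\frac G{\varphi(G)}\,\mathfrak S\sum_n\rho(n)\mathcal F_m(n)+O(\LL^{-3}).
$$
Cut $[X/2,3X]$ into intervals of length between $X/Z$ and $2X/Z$. Replacing $\mathcal F_m$ by its mean on each interval changes the last sum by $O(L^2/Z)$. We apply Lemma \ref{sieve}(ii), recall that $\mathfrak S\gg1/\log\LL$, and return to \eqref{S0M}. This gives
\begin{equation}\label{S0}
\mathcal S_0\geq\frac{\mathfrak SV^*}{50\LL}-\frac VL\quad(\rho=\rho^-),\qquad
\mathcal S_0\leq\frac{4\,\mathfrak SV^*}{\LL}+\frac VL\quad(\rho=\rho^+).
\end{equation}

\subsection{Study of $\mathcal S_1$}
The product $ds$ determines $d$ and $s$, and it is at most $D=2X^{13/20}$. We write $w$ as a Fourier integral. The frequencies $|t|>X^\varepsilon$ are negligible, so
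$$
\mathcal S_1\ll1+\max_{|t|\leq X^\varepsilon}\ \sum_{d\leq D}\Bigl|\sum_{m\in\mathbb Z}E(dm)e(tdm/X)\Bigr|.
$$
Condition \eqref{range} holds for $k\leq D$. By \eqref{Ehat} and Lemma \ref{gauss}, the inner sum is
$$
\frac1d\sum_{k\mid d}\ \sums_{c\bmod k}\hat E\Bigl(\frac ck+\frac tX\Bigr)\ll\frac1d\sum_{k\mid d}\kappa_a(k)\Omega(k,t)\Phi(k,t).
$$
Hence, by \eqref{OmPhi} and Lemma \ref{kappa},
\begin{align}
\mathcal S_1&\ll V\LL\sum_{k\leq D}\kappa_a(k)\bigl\{L^{-1/16}k^{-7/8}+X^{\delta-1+\varepsilon}D\bigr\}\nonumber\\
&\ll V\bigl\{L^{-1/16+\varepsilon}+X^{\delta-1/40+\varepsilon}\bigr\}.\label{S1}
\end{align}

\section{Study of $\mathcal S_2$}

\subsection{Separation of the variables}
Let $P^-$ and $P^+$ denote the least and the greatest prime factor, with $P^+(1)=1$. We use a classical device (see \cite[Chapter 3]{Ha}): multiply the prime factors of $s$ in decreasing order until the product first exceeds $X^{1/40}$. This gives a unique factorization
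$$
s=ns',\qquad n/P^-(n)\leq X^{1/40}<n,\qquad P^+(s')<P^-(n).
$$
Either $n$ is prime or $n\leq X^{1/20}$. In both cases $n\leq z$.

Split the range of $n$ into $O(\LL)$ intervals $n\sim N$, with $X^{1/40}\leq N\leq z$, and put $M=X/N$. The product of the other variables is at most $3M$. The condition $P^+(s')<P^-(n)$ is detected by
$$
\int_0^1e\bigl(\alpha P^-(n)-\alpha P^+(s')\bigr)\sum_{1\leq j\leq z}e(-j\alpha)\,d\alpha,
$$
at the cost of a factor $O(\LL)$. The weight $w$ is removed by Mellin inversion. Thus, for some such $N$,
$$
\mathcal S_2\ll\LL^2\sum_{1\leq m\leq3M}\tau_3(m)\Bigl|\sum_{n\sim N}\beta_nE(mn)\Bigr|,
$$
where $|\beta_n|\leq1$ and $\beta_n$ is supported on squarefree integers.

\subsection{The dispersion}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\mathcal S_2|^2\ll M\LL^{12}\,\mathcal V,\qquad\mathcal V=\sum_{m\in\mathbb Z}\Bigl|\sum_{n\sim N}\beta_nE(mn)\Bigr|^2 .
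\end{equation}
Put $S_n(\alpha)=\sum_mE(mn)e(m\alpha)$. Parseval's identity and Dirichlet's approximation theorem give
\begin{equation}\label{cover}
\mathcal V\leq\sum_{q\leq M^{1/2}}\int_{|\eta|\leq1/(qM^{1/2})}\ \sums_{b\bmod q}\Bigl|\sum_{n\sim N}\beta_nS_n\Bigl(\frac bq+\eta\Bigr)\Bigr|^2d\eta=\mathcal V_{=}+\mathcal V_{\neq}.
\end{equation}
Here we have expanded the square and separated the terms $n_1=n_2$ from the terms $n_1\neq n_2$.

\subsection{The diagonal terms}
Let $K\leq M^{1/2}$. The arcs in \eqref{cover} with $K/2<q\leq K$ have length at most $4K^{-2}$, and their centres are at least $K^{-2}$ apart. So each point of $\mathbb R/\mathbb Z$ lies in $O(\LL)$ arcs in all. By Parseval's identity, the bound $A(n)\ll X^\varepsilon$ and \eqref{sizeB},
$$
\mathcal V_=\ll\LL\sum_{n\sim N}\sum_m|E(mn)|^2\ll X^\varepsilon(V+V^2/X)\ll X^\varepsilon V.
$$
Since $V\geq X^{1-\delta}$, it follows that
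\begin{equation}\label{diag}
\mathcal V_=\ll\frac{V^2}M\cdot\frac{X^{\delta+\varepsilon}}N .
\end{equation}

\subsection{The off-diagonal terms}
By orthogonality,
$$
S_n\Bigl(\frac bq+\eta\Bigr)=\frac1n\sum_{\substack{j\bmod nq\\ j\equiv b\bmod q}}\hat E\Bigl(\frac j{nq}+\frac{t_n}X\Bigr),\qquad t_n=\frac{\eta X}n .
$$
The integer $d'=(j,nq)$ is coprime to $q$, so it divides $n$. Write $n=dd'$ and $j=d'c$. Then $j/(nq)=c/(dq)$, and $c$ runs over the reduced classes modulo $dq$ with $d'c\equiv b\pmod q$.

Put $T=1+M|\eta|$, so that $T\asymp1+|t_n|$. In the range of \eqref{cover} we have $qT\leq2M^{1/2}$, and therefore
\begin{equation}\label{dqT}
dqT\leq4(NX)^{1/2}.
\end{equation}
In particular \eqref{range} holds, and \eqref{Ehat} yields
$$
S_n\Bigl(\frac bq+\eta\Bigr)=\frac1n\sum_{\substack{n=dd'\\(d',q)=1}}\Omega(dq,t_n)\sum_{\h\bmod dq}\hat f\Bigl(\frac{\h}{dq},t_n\Bigr)K(b),
$$
where $K(b)$ is the sum \eqref{defK} formed with $d$, $d'$ and $\h$. Only $K(b)$ depends on $b$. For $n_1\neq n_2$ and $\ell=an_1n_2(n_1-n_2)$, Lemma \ref{corr} thus gives
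\begin{equation}\label{key}
\sums_{b\bmod q}S_{n_1}\Bigl(\frac bq+\eta\Bigr)\overline{S_{n_2}\Bigl(\frac bq+\eta\Bigr)}\ll\frac{\kappa_\ell(q)}{qN^2}\bigl(\Sigma(n_1)^2+\Sigma(n_2)^2\bigr),
\end{equation}
where $\Sigma(n)=\sum_{d\mid n}\kappa_a(d)\Omega(dq,t_n)\Phi(dq,t_n)$. By \eqref{OmPhi} and \eqref{dqT},
$$
\Sigma(n)^2\ll V^2\bigl\{L^{-1/8}q^{1/4}T^{-7/4}\,\mathfrak d_{1/8}(n)^2+X^{2\delta-1}Nq^2\,\mathfrak d_1(n)^2\bigr\}.
$$
We integrate \eqref{key} over $\eta$ and sum over $q$. The term containing $\Sigma(n_i)^2$ contributes
$$
\ll\frac{V^2}{N^2}\Bigl\{\frac{\mathfrak d_{1/8}(n_i)^2}{L^{1/8}M}\sum_q\frac{\kappa_\ell(q)}{q^{3/4}}+\frac{X^{2\delta-1}N\,\mathfrak d_1(n_i)^2}{M^{1/2}}\sum_{q\leq M^{1/2}}\kappa_\ell(q)\Bigr\}.
$$
We now apply Lemma \ref{kappa}, first to the sums over $q$ and then to the sums over $n_1$ and $n_2$. The result is
\begin{align}
\mathcal V_{\neq}&\ll V^2\bigl\{L^{-1/8+\varepsilon}M^{-1}+X^{2\delta-1+\varepsilon}N^2M^{-1/4}\bigr\}\nonumber\\
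&=\frac{V^2}M\bigl\{L^{-1/8+\varepsilon}+X^{2\delta-1/4+\varepsilon}N^{5/4}\bigr\}.\label{off}
\end{align}

\subsection{Conclusion}
We have $N\geq X^{1/40}$ and $N^{5/4}\ll X^{1/5}$. By \eqref{CS}, \eqref{cover}, \eqref{diag} and \eqref{off},
$$
|\mathcal S_2|^2\ll V^2\bigl\{L^{-1/8+\varepsilon}+X^{\delta-1/40+\varepsilon}+X^{2\delta-1/20+\varepsilon}\bigr\}.
$$
Since $\delta<1/40$, this bound and \eqref{S1} give $\mathcal S_1+\mathcal S_2\ll VL^{-1/20}$. Theorem \ref{main} now follows from \eqref{sandwich}, \eqref{split} and \eqref{S0}. \qed

\section{Proof of Corollary \ref{digits}}\label{secdigits}

The Fourier estimates in this section follow the method of Dartyge--Mauduit \cite{DM} and Maynard \cite{Ma}. Implied constants may depend on $g$.

Choose an allowed digit $u\in\{3,4\}$. Let $P=g^J$, and let $\mathcal D_J$ be the set of elements of $\mathcal D$ with $J+1$ digits and leading digit $u$. Let $f$ be the indicator function of $\mathcal D_J^2$, so that $V=(g-1)^{2J}$.

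For (i) take $Q=-x^2-y^2$, $a=n$ and $X=n/2$, and let $J$ be maximal subject to $50P^2\leq X$. For (ii) take $Q=x^2+y^2$ and $X=2u^2P^2+a$, with $J$ large; these values of $X$ suffice, since consecutive ones have bounded ratio. In both cases $P\asymp X^{1/2}$, $V\asymp X^\vartheta$, and the conditions on the support of $f$ hold. We shall show that $f$ is admissible with $G=2g$ and $\delta=1/42$.

Let $\Theta(\xi)=(g-1)^{-1}|\sum_be(b\xi)|$, where $b$ runs over the allowed digits, and put $\Theta_I(\xi)=\prod_{0\leq i<I}\Theta(g^i\xi)$. Then
$$
\Bigl|\sum_{x\in\mathcal D_J}e(x\xi)\Bigr|=V^{1/2}\Theta_J(\xi),\qquad
\Theta(\xi)\leq\min\Bigl(1,\ \frac1{g-1}\Bigl(1+\frac1{2\|\xi\|}\Bigr)\Bigr).
$$
For $g\geq10^{100}$ it follows that
$$
\sum_{0\leq j<g}\ \max_{j\leq g\xi\leq j+1}\Theta(\xi)\leq2+\frac2{g-1}\sum_{1\leq j\leq(g-1)/2}\Bigl(1+\frac g{2j}\Bigr)\leq\log g+5\leq g^\delta .
$$
The first $I$ digits of $\xi$ locate each $g^i\xi$, for $i<I$, in one of these $g$ intervals modulo $1$. Hence
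\begin{equation}\label{cells}
\sum_{0\leq j<g^I}\ \max_{j\leq g^I\xi\leq j+1}\Theta_I(\xi)\leq g^{\delta I},\qquad\int_0^1\Theta_I(\xi)\,d\xi\leq g^{(\delta-1)I}.
\end{equation}

We claim that, for $k\geq1$ and $U\geq1$,
\begin{equation}\label{hybrid}
\sum_{h\bmod k}\int_{|\lambda|\leq U}\Theta_J\Bigl(\frac hk+\frac\lambda P\Bigr)d\lambda\ll(kU)^\delta+kUP^{\delta-1}.
\end{equation}
If $kU>P$, the intervals $|\xi-h/k|\leq U/P$ cover the circle $O(kU/P)$ times, and the second bound in \eqref{cells} applies. If $kU\leq P$, choose $I$ and $I'$ with $g^I\leq k<g^{I+1}$ and $g^{I'}\leq U<g^{I'+1}$. Then $I+I'\leq J$, so
$$
\Theta_J(\xi)\leq\Theta_I(\xi)\,\Theta_{I'}(g^{J-I'}\xi).
$$
By \eqref{cells}, the maxima of the first factor on our $k$ intervals have sum $O(k^\delta)$. As a function of $\lambda$ the second factor has period $g^{I'}\asymp U$, so its integral is $O(U^\delta)$. This proves \eqref{hybrid}.

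Fix a smooth compactly supported $v$ equal to $1$ on $[3,5]$. By Fourier inversion and Lemma \ref{phase}, for $x\in\mathcal D_J$,
$$
e(\pm tx^2/X)=\int\Xi(\lambda)e(\lambda x/P)\,d\lambda,\qquad\Xi(\lambda)\ll T^{-1/2}(1+|\lambda|/T)^{-3},
$$
where $\Xi$ is the Fourier transform of $v(s)e(\pm tP^2s^2/X)$ and $T=1+|t|$. We apply \eqref{hybrid} with $U=T,2T,4T,\dots$, in each of the two variables. This gives
$$
\Phi(k,t)\ll\frac VT\bigl((kT)^\delta+kTP^{\delta-1}\bigr)^2\ll V\Bigl\{\frac{(kT)^{1/21}}T+X^{\delta-1}k^2T\Bigr\},
$$
and \eqref{A1} follows.

Now let $\boldsymbol\xi$ and $t$ be as in \eqref{A2}. One coordinate $\xi$ of $\boldsymbol\xi$ satisfies $\|g^i\xi\|\geq1/Z$ for all $i\geq0$. If $\|\zeta\|<1/(2g)$, then $\|g\zeta\|=g\|\zeta\|$. So the indices $i$ with $\|g^i\xi\|\geq1/(2g)$ occur with gaps $O(\log Z)$. At such an index $\Theta(g^i\xi)\leq1-c$ for some $c=c(g)>0$, because two consecutive digits are allowed. Fix all but the last $I=[J/2]$ digits of the corresponding variable. The quadratic phase is then constant up to $O(ZP^{-1/2})$. Therefore, for some $c'>0$,
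$$
\hat f(\boldsymbol\xi,t)\ll V\bigl(\Theta_I(\xi)+ZP^{-1/2}\bigr)\ll V\exp(-c'\LL^{3/5}),
$$
which proves \eqref{A2}.

It remains to bound $V^*$. The polynomial $F$ has at most $2p-1$ zeros modulo any prime $p$. Hence $(F(x,y),g)=1$ for at least $\varphi(g)^2>2g$ pairs $(x,y)$ modulo $g$, and one of these pairs consists of allowed digits. If $g$ is odd, we can also make $F$ odd by choosing the parity of the penultimate digit of $x$. Thus $V^*\gg V$. Finally $\mathfrak S\asymp\mathfrak s(|a|)$, and Theorem \ref{main} gives both assertions. \qed

\section{Proof of Corollary \ref{strip}}\label{secstrip}

For (i) we again take $Q=-x^2-y^2$, $a=n$ and $X=n/2$. In both cases let $G=2|\Delta|$, $P=X^{1/2}$ and $Y=X^\theta$, and fix $\delta$ with $1/2-\theta<\delta<1/40$. Let $\mathbf u$ be the unit vector along $\mathcal R$, and let $\mathbf v$ be a unit vector orthogonal to $\mathbf u$ with respect to $Q$. Then $Q(\mathbf u)Q(\mathbf v)\neq0$. Define
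$$
f(s_1P\mathbf u+s_2Y\mathbf v)=v_1(s_1)v_2(s_2),
$$
where $v_1,v_2:\mathbb R\to[0,1]$ are fixed non-zero smooth functions and $v_2$ is supported on $[-1,1]$. We take $v_1$ supported on $[1/4,1/2]$ in case (i), and on $\{s>0:\ 5/4\leq Q(\mathbf u)s^2\leq7/4\}$ in case (ii). The conditions on the support of $f$ hold, and $V\asymp PY$, so $V\geq X^{1-\delta}$. In case (i) the basis $\mathbf u,\mathbf v$ is orthonormal, and all estimates are uniform in $\mathcal R$.

By Poisson summation, $\hat f(\boldsymbol\xi,t)=\sum_{\mathbf m\in\mathbb Z^2}\mathcal I(\boldsymbol\xi+\mathbf m)$, where
$$
\mathcal I(\boldsymbol\zeta)=\int_{\mathbb R^2}f(\x)\,e\bigl(\boldsymbol\zeta\cdot\x+tF(\x)/X\bigr)\,d\x .
$$
This integral factors in the coordinates $s_1,s_2$. Put $T=1+|t|$ and $T'=1+|t|Y^2/X$. Lemma \ref{phase} gives $\mathcal I(\mathbf 0)\ll V/T$ and
$$
\mathcal I(\h/k)\ll\frac{PY}{(TT')^{1/2}}\Bigl(1+\frac{|\h\cdot\mathbf u|}{H_1}+\frac{|\h\cdot\mathbf v|}{H_2}\Bigr)^{-3},\qquad H_1=\frac{kT}P,\quad H_2=\frac{kT'}Y .
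$$
For any $U_1,U_2>0$, the number of non-zero $\h\in\mathbb Z^2$ with $|\h\cdot\mathbf u|\leq U_1$ and $|\h\cdot\mathbf v|\leq U_2$ is $O(U_1U_2+U_1+U_2)$. We sum dyadically and use $T'\leq T\leq T'P^2/Y^2$. This yields
\begin{equation}\label{nonzero}
\sum_{\h\neq\mathbf 0}|\mathcal I(\h/k)|\ll\frac{PY}{(TT')^{1/2}}(H_1H_2+H_1+H_2)\ll k^2T+kP.
\end{equation}
Since $VX^{\delta-1}\geq1$, condition \eqref{A1} follows.

By \eqref{nonzero} we also have $\hat f(\boldsymbol\xi,t)\ll ZP\ll V/Z$ for $|t|\leq Z$ and for every non-zero $\boldsymbol\xi$ of order at most $Z$. This proves \eqref{A2}. It shows moreover that the mass of $f$ is asymptotically equidistributed among the classes modulo $G$. As $F$ has no fixed prime divisor, it is coprime to $G$ on at least one class. Hence $V^*\gg V$, and Theorem \ref{main} gives the corollary. \qed

\end{document}
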